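\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\X{\mathbb X}
\def\E{\mathbb E}\def\P{\mathbb P}
\def\cE{\mathcal E}\def\cN{\mathcal N}\def\cC{\mathcal C}\def\cL{\mathcal L}
\def\cG{\mathcal G}\def\cD{\mathcal D}\def\cR{\mathcal R}\def\cF{\mathcal F}
\let\Im\undefined\let\Re\undefined
\DeclareMathOperator{\Im}{Im}\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Var}{Var}

\title{Absolutely Continuous Spectrum of Random Orbital Schr\"odinger
Operators on Graphs of Spectral Dimension Greater than Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

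\begin{document}
\maketitle

\begin{abstract}
We study random operators $H=(T+U)\otimes 1+\lambda V$ on $\ell^2(\X;\C^N)$,
where $T$ is the adjacency matrix of a graph $\X$, $U$ is an arbitrary bounded
potential, and $V$ consists of iid real symmetric Cauchy matrices. Suppose that
$\X$ is volume doubling and satisfies a Sobolev--Poincar\'e inequality of some
dimension $d>2$. We prove that for every $\lambda>0$ and every bounded interval
the spectrum there is almost surely purely absolutely continuous (ac), provided
the fixed number $N$ of orbitals is large. On a recurrent graph there is no ac
spectrum for any $N$. Hence, on transitive graphs of polynomial growth and on
fractal graphs with sub-Gaussian heat kernel bounds, the model has a metallic
phase if and only if the spectral dimension exceeds two. The proof replaces
Fourier analysis by a martingale of electrical networks.
\end{abstract}

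\tableofcontents

\section{Introduction}

This paper asks on which graphs extended states can survive homogeneous
disorder. We answer the question within two large classes of graphs of
polynomial growth, for a random Schr\"odinger operator with a large but fixed
number of orbitals per vertex.

For a long time, ac spectrum under homogeneous disorder was known only on trees
and their relatives \cite{Klein,ASW}, where the Green function obeys a
recursion. According to the scaling theory of localization \cite{AALR}, the
decisive property is the growth of the conductance with the size of the sample.
On a general graph this places the threshold at spectral dimension two
\cite{RT}. The lattices $\Z^d$ are treated in the recent preprints
\cite{OAI3,OAI2}. Our aim is a result which needs no lattice structure, no
periodicity of the background, and no integer dimension.

\subsection{Statement of the main result}

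Let $\X$ be an infinite connected graph of bounded degree. On
$\ell^2(\X)\otimes\C^N$ we consider
\begin{equation}
 H=(T+U)\otimes 1+\lambda\bigoplus_{x\in\X}V_x ,
\end{equation}
where:
\begin{enumerate}
\item $T$ is the adjacency matrix of $\X$.
\item $U$ is multiplication by an arbitrary bounded real function.
\item $\lambda>0$ is the strength of the disorder.
\item The $V_x$ are independent real symmetric $N\times N$ matrices with density
proportional to $\det(1+V^2)^{-(N+1)/2}$.
\end{enumerate}
For $N=1$ this is the Anderson model with Cauchy potential \cite{Lloyd}. In
general it is its orbital version in the sense of Wegner \cite{Wegner}. The
operator is essentially self-adjoint on the finitely supported functions. We
first note an obstruction.

\begin{proposition}\label{prop:rec}
If simple random walk on $\X$ is recurrent, then for all $N$, $\lambda$ and $U$
the operator $H$ almost surely has no ac spectrum.
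\end{proposition}

In the opposite direction we use two assumptions, which are made precise in
Subsection~\ref{sec:ass}.
\begin{itemize}
\item[\bf A1:] The graph is volume doubling.
\item[\bf A2:] It satisfies a Sobolev--Poincar\'e inequality of some dimension $d>2$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $\X$ satisfy {\bf A1} and {\bf A2}, let $U$ be bounded, $\lambda>0$, and let
$I$ be a bounded open interval. There is $N_0$ such that for every $N\ge N_0$,
almost surely, $I\subset\sigma_{\rm ac}(H)$ and $H$ has no singular spectrum
in $I$.
\end{theorem}

Nothing is assumed about the spectrum of $T+U$. It may be pure point in $I$, or
have a gap there. Together, the two statements identify the lower critical
dimension.

\begin{corollary}\label{cor:main}
Let $\X$ be a vertex-transitive graph of polynomial growth, or a graph with
volume growth $r^{d_f}$ and two-sided sub-Gaussian heat kernel bounds of walk
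dimension $d_w$. Let $d_s$ be its spectral dimension, that is, the growth
exponent in the first case and $2d_f/d_w$ in the second.
\begin{enumerate}
\item If $d_s>2$, the conclusion of Theorem~\ref{thm:main} holds.
\item If $d_s\le2$, there is almost surely no ac spectrum, for any $N$.
\end{enumerate}
\end{corollary}

\subsection{The assumptions}\label{sec:ass}

Write $B(x,r)$ for the closed balls in the graph distance $d(x,y)$, and $tB$ for
the concentric dilate of a ball $B$. For $\Lambda\subset\X$ let $\cE(g;\Lambda)$
be the sum of $(g(x)-g(y))^2$ over the edges inside $\Lambda$, and let
$\cE(g)=\cE(g;\X)$.

Assumption {\bf A1} means that $|2B|\le C_1|B|$ for all balls. Consequently, for
some $d_0$, an $r$-separated subset of a ball of radius $tr$, $t\geq1$, has at
most $Ct^{d_0}$ points. Assumption {\bf A2} means that, with $q=2d/(d-2)$,
\begin{equation}\label{eq:sob}
 \min_{t\in\mathbb R}\|g-t\|_{\ell^q(B)}^2\le C_2\,\cE(g;C_2B)
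\end{equation}
for all balls and all real $g$. The inequality weakens as $q$ grows, so we take
$q\ge4$. Letting the radius tend to infinity gives
\begin{equation}\label{eq:gsob}
 \|g\|_q^2\le C_2\,\cE(g),\qquad g\in\ell^2(\X).
\end{equation}

Appendix~\ref{app:geo} verifies the assumptions for the graphs of
Corollary~\ref{cor:main}. Examples are the Cayley graphs of the Heisenberg group
and the transient Sierpinski carpets \cite{BB1}. Every value $d_s>2$ occurs
\cite{Barlow}.

\subsection{Relation with previous results}

On regular trees, ac spectrum at weak disorder was proved by Klein \cite{Klein}.
Aizenman, Sims and Warzel \cite{ASW} found a proof based on fluctuation bounds,
which admits a radially periodic background. The phase diagram on trees has
since been described in much detail \cite{AW,AL}, and a hyperbolic lattice is
treated in \cite{BO}. All these graphs grow exponentially. On $\Z^3$, a metallic
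phase was established for a supersymmetric model of the transition in \cite{DSZ}.

The closest earlier work is the OpenAI preprint \cite{OAI3}. It obtains purely
ac spectrum on an interval for the scalar Anderson model on $\Z^d$, $d\ge3$, at
weak uniform disorder. Yang and Yin \cite{YY} explain and develop its method. We
use no result of these papers, but the following ideas are from \cite{OAI3}:
exchanging artificial damping for true disorder step by step; following the
inverse of the Laplacian built from squared resolvent entries, together with
fourth moments of rows; running trials on tiles and leaving failures pending;
and clearing a failure later by exposing the sites on which it concentrates.

The argument of \cite{OAI3} starts from Fourier estimates, compares with the
lattice Laplacian, and corrects the energy self-consistently at every scale.
Here the geometry enters only through {\bf A1} and \eqref{eq:sob}, which is what
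allows $d$ to approach two. The Cauchy law makes the self-consistency
unnecessary: the damping is removed from a few channels at a time, completely,
and the averaging is exact \cite{Lloyd,Brouwer}. Failures are cleared by a short
argument based on Kolmogorov's weak-type inequality. Our theorem does not
contain that of \cite{OAI3}, since it concerns a different random potential.

The open channels below are B\"uttiker's probes \cite{But}. The analysis of a
randomized Gaussian elimination by matrix martingales is due to Kyng and
Sachdeva \cite{KS}. The passage from positivity of the spectral density to
purity follows Jak\v si\'c and Last \cite{JL}.

\section{A criterion for ac spectrum}

\subsection{Ports and the reflection criterion}

The Cauchy ensemble is the Cayley transform of the circular orthogonal ensemble
\cite{Brouwer}. Thus we may write
\begin{equation}
 V_x=-i(1+\Theta_x)(1-\Theta_x)^{-1},\qquad \Theta_x=W_x\Phi_xW_x^T ,
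\end{equation}
with $W_x$ Haar distributed on the unitary group, $\Phi_x$ diagonal with
uniformly distributed unimodular entries (\emph{phases}), and all of these
independent. For $\Im z\ge0$ let
\[
 \sigma(z)=(T+U-z+i\lambda)(T+U-z-i\lambda)^{-1}.
\]
This matrix is symmetric. It is unitary for real $z$, and
$\|\sigma(z)\|\le1-c\Im z$ for $z$ in a bounded set. Since
$\sigma(z)=1+2i\lambda(T+U-z-i\lambda)^{-1}$, the commutator $[\sigma,g]$ equals
$[T,g]$ multiplied on both sides by boundedly invertible operators. Therefore
\begin{equation}\label{eq:comm}
 c\,\cE(g)\le\|[\sigma(E),g]\|_{HS}^2\le C\,\cE(g),
\end{equation}
uniformly for real $E$ in bounded sets.

A \emph{port} is a pair $a=(x_a,i_a)\in\X\times\{1,\dots,N\}$. Distances between
ports are those between their vertices. A \emph{frame} is a direct sum
$W=\bigoplus W_x$ of unitaries, and we put $\Sigma_z=W^T(\sigma(z)\otimes1)W$. A
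\emph{configuration} is a symmetric matrix $Z=\bigoplus_xZ_x$ with
$ZZ^*=1-1_A$, for some set $A$ of \emph{open} ports. The other ports are
\emph{closed}. Let
\[
 \Gamma_z(Z)=\Sigma_z(1-Z\Sigma_z)^{-1}.
\]
The \emph{true configuration} is $W^*\Theta\overline W$. In the frame formed by
the Haar matrices above it equals $\Phi$. For $\Im z>0$, the Neumann series
gives the \emph{mean value property}: averaging $\Gamma_z(Z)$ over independent
uniform phases on the diagonal of $Z$ replaces them by zero.

Fix a port $o$, open it in the true configuration, and let $F_o(z)$ be the
$(o,o)$ entry of the resulting $\Gamma_z$. It does not depend on the frame away
from $x_o$. The vector $\psi=\Gamma_ze_o$ solves $\psi=\Sigma_z(e_o+Z\psi)$,
which shows that $|F_o|\le1$. So for almost every $E$ the limit $F_o(E+i0)$
exists almost surely.

\begin{theorem}\label{thm:crit}
\begin{enumerate}
\item If $\P(|F_o(E+i0)|<1)>0$ for almost every $E\in I$, then the conclusion of
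Theorem~\ref{thm:main} holds.
\item If $|F_o(E+i0)|=1$ almost surely, for every port $o$ and almost every $E$,
then $H$ almost surely has no ac spectrum.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:crit}.

\subsection{The electrical network of the open ports}

Now fix a real energy $E$ and drop it from the notation. Call $Z$ \emph{regular}
if $1-Z\Sigma$ has a bounded inverse. Then $\Gamma=(\Sigma^*-Z)^{-1}$ is
symmetric, and unitarity of $\Sigma$ gives
\begin{equation}\label{eq:ward}
 \Gamma1_A\Gamma^*=1+\Gamma Z+Z^*\Gamma^* .
\end{equation}
In particular the \emph{scattering matrix} $S=\Gamma_{AA}$ is symmetric and
unitary. If $1-\Gamma Y$ is invertible, the configuration $Z+Y$ is regular, and
\begin{equation}\label{eq:res}
 \Gamma(Z+Y)=\Gamma+\Gamma M(Y)\Gamma,\qquad
 M(Y):=Y(1-\Gamma Y)^{-1}=Y+Y\Gamma(Z+Y)Y .
\end{equation}

The matrix $P_{ab}=|S_{ab}|^2$ is symmetric and stochastic. Let $w$ be its
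off-diagonal part, with rows $w_a$, and write $w(a,Q)=\sum_{b\in Q}w_{ab}$ and
$\mu_a=w(a,A)=1-|S_{aa}|^2$. We regard $w$ as a system of conductances, with
Laplacian $\cL=1-P$ and energy
\[
 D(f)=\tfrac12\sum_{a,b\in A}w_{ab}(f_a-f_b)^2=\tfrac12\|[S,f]\|_{HS}^2 .
\]
Closing one port $x$ with the phase $\theta$ gives
\begin{equation}\label{eq:one}
 \Gamma'=\Gamma+\zeta\,\Gamma e_xe_x^T\Gamma,\qquad
 S'_{ab}=S_{ab}+\zeta S_{ax}S_{xb},\qquad
 \zeta=\frac{\theta}{1-\theta S_{xx}} .
\end{equation}
If $\mu_x>0$ and $\theta$ is uniform, then $\E\zeta=0$ and
$\E|\zeta|^2=1/\mu_x$. Hence, for $a\ne b$,
\begin{equation}\label{eq:xi}
\begin{gathered}
 w'_{ab}=w_{ab}+\mu_x^{-1}w_{ax}w_{xb}+\xi^x_{ab},\qquad \E\,\xi^x=0,\\
 \xi^x_{ab}=2\Re\big(\zeta\,\overline{S_{ab}}S_{ax}S_{xb}\big)
 +\big(|\zeta|^2-\mu_x^{-1}\big)w_{ax}w_{xb}.
\end{gathered}
\end{equation}
On average this is the star--mesh transformation, so that
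$\E D'(f)=\min_{f_x}D(f)$.

\begin{proof}[Proof of Proposition~\ref{prop:rec}]
Let $g$ be finitely supported with $g(x_o)=1$, and put $f_a=g(x_a)$. Start from
$Z=0$, where $D(f)\le CN\cE(g)$ by \eqref{eq:comm}. Close all ports over the
support of $g$, except $o$, with their true phases. Each step is almost surely
regular, and $\E D(f)$ does not increase. (A port with $\mu_x=0$ is decoupled
and has no effect.) At the end $D(f)=1-|S_{oo}|^2$. By the mean value property
and the limit $\Im z\downarrow0$, the number $S_{oo}$ is a conditional
expectation of $F_o(E+i0)$. Thus $\E|F_o(E+i0)|^2\ge1-CN\cE(g)$. By recurrence
$\cE(g)$ can be made arbitrarily small, and Theorem~\ref{thm:crit} applies.
\end{proof}

\subsection{Outline of the proof}

We want to close all ports except $o$ while keeping $|S_{oo}|\le1/2$. This is
done in stages, indexed by a scale $n$ which is squared at each stage. Two
properties support each other. If the rows $w_a$ are spread out, the noise $\xi$
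hardly lowers the energy $D$, which therefore continues to dominate the
Dirichlet form of $\X$. Conversely, this domination and the Sobolev inequality
make the random walk $P$ spread, so that the rows become flatter when the open
ports are thinned out. Both implications are proved in Section~\ref{sec:fluct}.

On each finite tile they fail with a small probability. When that happens we
continue with substitute phases and call the affected ports \emph{pending}. Some
stages later, a small group of pending ports is a perturbation of low rank, and
Section~\ref{sec:repair} shows how to restore its true values at little cost.
Section~\ref{sec:proof} shows that large groups are rare.

\section{Deterministic estimates}

\subsection{Scales and admissible configurations}

Put $\gamma=2/q\le1/2$ and $\delta=\gamma^2/64$. We choose $\varepsilon>0$ small
in terms of $\gamma$, and then $\nu>0$ small in terms of $\varepsilon$ and
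$C_1$. For $n\ge N$ let
\[
 s=n^{-\varepsilon},\qquad \ell=n^{\nu},\qquad L=n^{2p-1},
 \qquad\text{where}\quad p=2m+5,\quad m=m_0\lceil1/\nu\rceil .
\]
The integer $m_0$ is defined as follows. A \emph{tile} is a ball of radius $20L$
about a point of a fixed maximal $10L$-separated set. By {\bf A1} the tiles can
be colored with $m_0=m_0(C_1)$ colors, so that centers of equal color are more
than $100L$ apart.

Constants $C,c>0$ may depend on $\X$, $\|U\|$, $\lambda$, $I$ and the exponents,
but not on $N$, $n$ or $E\in I$. We always take $N$ sufficiently large.

For a real function $f$ on a set $A$ of ports, and a ball $B$, let
\[
 \cN_B(f)=\inf_g\Big\{N\cE(g;C_2B)+\sum_{a\in A,\ x_a\in B}(f_a-g(x_a))^2\Big\}.
\]
Define $\cN(f)$ in the same way, with $\X$ in place of the balls and
$g\in\ell^2(\X)$. These are quadratic forms, and they decrease when $f$ is
restricted to fewer ports.

Spatial decay is measured by the submultiplicative norm
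\[
 \|K\|_R=\sup\big\{\|e^fKe^{-f}\|:\ f\text{ real, bounded and
 $1/R$-Lipschitz on }\X\big\}.
\]
It decreases with $R$, and $|K_{ab}|\le\|K\|_R\,e^{-d(a,b)/R}$. A set of ports
is \emph{$r$-sparse} if $d(a,b)+|i_a-i_b|/N\ge r$ for any two of its elements.
A constant $\beta>0$ is fixed in Lemma~\ref{lem:init}.

\begin{definition}\label{def:adm}
A regular configuration is \emph{admissible} at scale $n$ if its open ports are
$(n/N^2)$-sparse and
\[
 \|\Gamma\|_{L/n^4}\le e^{Cn},\qquad |S_{aa}|\le\tfrac12,\qquad
 \|w_a\|_2^2\le n^{-\delta/2},\qquad D\ge\beta\cN .
\]
The passage to a regular configuration with open ports $A'\subset A$ is
\emph{mild} if $|S'_{aa}-S_{aa}|\le n^{-c}$ on $A'$, and every $f\in\ell^2(A')$
has an extension $\hat f\in\ell^2(A)$ with
\[
 D'(f)\ge(1-n^{-c})D(\hat f)-n^{-c}\cN(\hat f).
\]
\end{definition}

A mild passage lowers the constant in a bound $D\ge\beta'\cN$, $\beta'\le2\beta$,
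by at most $Cn^{-c}$. The constant in $e^{Cn}$ will grow during the $m+1$ steps
of a stage, and will be reset to $1$ at its end.

\subsection{Consequences of the Sobolev inequality}

\begin{lemma}\label{lem:kato}
For every $f$ and every ball $B$ there is a number $t$ with the following
property. If $\pi\ge0$ is supported on the ports of $A$ in $B$, with
$\sum_a\pi_a\le1$ and $\sup_a\pi_a\le\kappa\le1$, then
\[
 \sum_a\pi_a(f_a-t)^2\le C\kappa^\gamma\,\cN_B(f).
\]
\end{lemma}

\begin{proof}
Take a minimizer $g$ and the number $t$ from \eqref{eq:sob}. The image of $\pi$
on $\X$ has mass at most $1$ and is bounded by $N\kappa$. By H\"older's
inequality,
$\sum\pi_a(g(x_a)-t)^2\le(N\kappa)^\gamma\|g-t\|^2_{\ell^q(B)}
\le C\kappa^\gamma N\cE(g;C_2B)$.
The sum $\sum\pi_a(f_a-g(x_a))^2$ is at most $\kappa\,\cN_B(f)$.
\end{proof}

The case $\kappa=1$ bounds the squared oscillation of $f$ in $B$ by $C\cN_B(f)$.

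\begin{lemma}\label{lem:spread}
In an admissible configuration, if $\varphi\ge0$ and $\|\varphi\|_1\le1$, then
\[
 \|P^j\varphi\|_2\le e^{-cj}\|\varphi\|_2+Cn^{-\gamma/6}\qquad(j\geq0).
\]
\end{lemma}

\begin{proof}
Let $r=n/N^2$ and $k=n^{\gamma/3}$. Then $k\le N\max(1,r)^\gamma$, as one sees
by treating $n\le N^3$ and $n>N^3$ separately. We claim that for any set
$Q\subset A$ with $|Q|\le k$,
\begin{equation}\label{eq:small}
 \sum_{a\in Q}g(x_a)^2\le C\big(1+k\max(1,r)^{-\gamma}\big)\cE(g)\le CN\cE(g).
\end{equation}
For $r\le10C_2$ this follows from \eqref{eq:gsob}. Otherwise apply
\eqref{eq:sob} on the balls $B_a=B(x_a,r/3C_2)$, whose dilates $C_2B_a$ are
disjoint. The optimal constants $t_a$ satisfy $\sum_a(g(x_a)-t_a)^2\le C\cE(g)$,
and $t_a^2|B_a|^\gamma\le C\cE(g)$ by \eqref{eq:gsob}. Since $|B_a|\ge cr$, the
claim follows.

By \eqref{eq:small}, a function supported on $Q$ has
$\|f\|_2^2\le C\cN(f)\le CD(f)$. As $P$ has nonnegative entries, this gives
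$\|1_QP1_Q\|\le1-c$. Choose $Q=\{\varphi>2/k\}\cup\{P\varphi>2/k\}$. Then
$\|P\varphi\|_2\le(1-c)\|\varphi\|_2+2\sqrt{2/k}$, and we iterate.
\end{proof}

\subsection{Locality}

Call a matrix $K$ \emph{negligible} if $\|K\|_{nL}\le e^{-n^2/4}$. By
Lemma~\ref{lem:kato}, the sum of $(f_a-f_b)^2$ over pairs at distance at most
$t$, $t\ge1$, is bounded by $CN^2t^{2d_0}\cN(f)$. Hence
\begin{equation}\label{eq:negl}
 \|[K,f]\|_{HS}^2\le e^{-n}\cN(f)\qquad\text{for negligible }K .
\end{equation}
If $\|\Gamma\|_{L/n^2}\le e^{Cn}$, then by Schur's test any matrix formed from
entries $\Gamma_{ab}$ with $d(a,b)>L$ has $\|\cdot\|_{nL}\le e^{-n^2/3}$.

\begin{lemma}\label{lem:local}
Let $Z$ be regular, with $\|\Gamma\|_R\le e^{Cn}$.
\begin{enumerate}
\item If $Y$ closes open ports with phases and $\|M(Y)\|\le\sqrt n$, then
$\|\Gamma(Z+Y)\|_{n^2R}\le e^{C'n}$.
\item Let $R\le L/n^2$. Let the changes $Y_i$ be supported over sets
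$\Lambda_i\subset\X$ of diameter at most $nL$ and mutual distance greater than
$2L$, and suppose $\|M(Y_i)\|\le e^{Cn}$. Let $\Omega_i$ be the $L$-neighborhood
of $\Lambda_i$, and $Y=\sum Y_i$. Then $Z+Y$ is regular and
$\|\Gamma(Z+Y)\|_{nL}\le e^{C'n}$. Up to negligible matrices,
\[
 M(Y)=\sum_iM(Y_i),\qquad
 \Gamma(Z+Y)=\Gamma+\sum_i1_{\Omega_i}\Gamma M(Y_i)\Gamma1_{\Omega_i}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $f$ be bounded and $1/R$-Lipschitz. The entire function
$S_t=e^{tf}Se^{-tf}$ has norm $1$ on the imaginary axis and at most $e^{Cn}$ for
$\Re t=\pm1$. By the three lines theorem its norm is at most $e$ for
$|\Re t|\le1/(Cn)$. Cauchy's estimate gives $\|S_t-S\|\le C/n$ at $t=n^{-2}$.
Therefore $e^{tf}Me^{-tf}=M(1-(S_t-S)M)^{-1}$ has norm at most $2\sqrt n$. Now
use \eqref{eq:res}.

2. Put $M_0=\sum M(Y_i)$, so that $\|M_0\|_{nL}\le e^{Cn+1}$. Let
$\Gamma^{\rm off}=\sum_{i\ne j}1_{\Lambda_i}\Gamma1_{\Lambda_j}$. Then
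$M(Y)=(1-M_0\Gamma^{\rm off})^{-1}M_0$, with a Neumann series that converges in
$\|\cdot\|_{nL}$. Both $\Gamma^{\rm off}$ and
$\sum_i1_{\Omega_i^c}\Gamma1_{\Lambda_i}$ have norm at most $e^{-n^2/3}$, and
the assertions follow from \eqref{eq:res}.
\end{proof}

\section{Fluctuation bounds}\label{sec:fluct}

Throughout this section the configuration is admissible, and
\begin{equation}\label{eq:u}
 \sup_a\|w_a\|_2^2\le u,\qquad n^{-\gamma/4}\le u\le n^{-\delta/2}.
\end{equation}

\subsection{Closing the ports of one tile}

We use Freedman's inequality for matrices \cite{Tropp}. A martingale of
$k_1\times k_2$ matrices which starts at zero, has increments of norm at most
$b$, and has row and column predictable variations of norm at most $v$, ever
reaches the norm $t$ with probability at most
$(k_1+k_2)\exp(-t^2/(2v+2bt/3))$.

\begin{lemma}\label{lem:mart}
Let at most $n^C$ ports be closed in uniformly random order, with independent
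uniform phases. When the next port is $x$, add to a running sum a matrix $K^x$
of size at most $n^C$, which depends on the past and on the phase of $x$.
Suppose that at each step $\|K^x\|\le v$ and
\[
 \Big\|\sum_x\E K^x\Big\|\le v,\qquad
 \Big\|\sum_x\E K^xK^{x*}\Big\|\le v^2,\qquad
 \Big\|\sum_x\E K^{x*}K^x\Big\|\le v^2,
\]
where $x$ runs over the remaining ports and $\E$ averages its phase. Then the
running sum stays below $\ell v$ in norm, with probability at least
$1-e^{-c\ell}$.
\end{lemma}

\begin{proof}
When $j$ ports remain, the conditional mean and variances are at most $v/j$ and
$v^2/j$. Since $\sum1/j\le C\log n$, Freedman's inequality gives the claim.
\end{proof}

\begin{theorem}\label{thm:tile}
Let $Q$ be a set of open ports in a tile $B(y,20L)$, let $A'=A\setminus Q$, and
suppose that $w(a,A')\ge s$ for all $a\in Q$. Let $\Omega$ be the set of open
ports in $B=B(y,21L)$, let $D_\Omega$ be the energy of the edges inside
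$\Omega$, and put
\[
 K=w_{\cdot Q}\,(\cL_{QQ})^{-1}\,w_{Q\cdot}\,.
\]
Let $Y$ close $Q$ with independent uniform phases. With probability at least
$1-e^{-c\ell}$:
\begin{enumerate}
\item $Z+Y$ is regular and $\|M(Y)\|\le2s^{-2}$.
\item For $a,b\in\Omega\setminus Q$ one has
$|S'_{ab}-S_{ab}|^2\le\ell(K_{ab}+\rho_{ab})$, where $\sum_b\rho_{ab}^2\le su$.
\item For every $f$ on $\Omega\setminus Q$,
\[
 D'_\Omega(f)\ge(1-s)\min_{\hat f}D_\Omega(\hat f)-s\,\cN_B(f),
\]
the minimum being over the extensions of $f$ to $\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
Close the ports of $Q$ in uniformly random order. The sets $A$, $A'$ keep their
meaning. The symbols $S,w,\cL,\Gamma,D_\Omega$ refer to the current time $t$,
and $Q_t$ is the part of $Q$ which is still open. For open $a$ let
$y_a=1_A\Gamma e_a$. On functions on the open ports of $\Omega$ define
\[
 \cD_t(f)=D_\Omega(f)+\cN_B(f|_{\Omega\setminus Q}),\qquad
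 \cR_t(\chi)=\sup_f\big\{2\langle\chi,f\rangle-\cD_t(f)\big\},
\]
where $\chi$ is supported on $\Omega\setminus Q$ and has sum zero. We stop as
soon as one of the following fails:
\begin{gather}
 \|\Gamma_{AA}\|\le s^{-2},\qquad
 \vartheta_a:=3s^{-1}w(a,A')-\|y_a\|^2\ge1\quad(a\in Q_t),\label{eq:s1}\\
 |S_{aa}|\le\tfrac23,\qquad \|w_a\|_2\le\kappa:=s^{-2}\sqrt u
 \quad(a\text{ open}),\label{eq:s2}\\
 \cR_t\le2\cR_0 .\label{eq:s3}
\end{gather}
They hold initially, with $\vartheta_a\ge2$. We prove stronger bounds up to and
including the stopping step, so that the process does not stop early.

The sign $\lesssim$ hides a factor $Cs^{-k}$ with an absolute exponent $k$. Our
choice of $\varepsilon$ and $\nu$ is such that any quantity
$\lesssim\ell^2\kappa^{\gamma/2}$ is at most $s$. Sums over $x$ run over $Q_t$.
Before the stop, $|\zeta|\le3$, and for $a\in Q_t$ we have $w(a,A')\ge s/3$ and
$\|y_a\|^2\le3/s$.

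\smallskip\noindent
\emph{Step 1: the conditions \eqref{eq:s1}.}
By \eqref{eq:ward}, $\|\sum_xy_xy_x^*\|\le3s^{-2}$. The increment of
$\Gamma_{AA}$ is $\zeta y_xy_x^T$, and all $y_x$ lie in the span of the initial
columns $Se_b$, $b\in Q$. Lemma~\ref{lem:mart} gives
$\|\Gamma_{AA}\|\le1+C\ell s^{-3/2}<s^{-2}$. With \eqref{eq:res}, this also
yields assertion 1.

Next, $\vartheta_a=\langle y_a,Oy_a\rangle$ with $O=3s^{-1}1_{A'}-1$, and
$y_a'=y_a+\zeta S_{xa}y_x$. The increment of $\vartheta_a$ is
\[
 2\Re\big(\zeta S_{xa}\langle y_a,Oy_x\rangle\big)+|\zeta|^2w_{ax}\vartheta_x .
\]
The last term is nonnegative. The first is centered, and its squares sum to
$\lesssim\kappa$. So $\vartheta_a\ge2-s$.

By \eqref{eq:res} and the decay of the initial $\Gamma$, the entries of $S$ with
an index outside $\Omega$ change by at most $e^{-n}$ in Hilbert--Schmidt norm.
Likewise $\|1_{\Omega^c}Se_x\|\le e^{-n}$ for $x\in Q_t$.

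\smallskip\noindent
\emph{Step 2: the noise.}
Extend $\xi^x$ by zero on the diagonal and on the index $x$. Let $\Xi^x$ be the
Laplacian with the signed conductances $\xi^x$, and
$\|f\|_x^2=\sum_aw_{xa}f_a^2$. The off-diagonal part of $S$ has norm at most
$2$. Orthogonality of the rows $a$ and $x$ of $S$ gives
$|\sum_b\xi^x_{ab}|\le Cw_{ax}$. Hence \eqref{eq:xi} implies
\begin{equation}\label{eq:bil}
 |\langle f,\xi^xf'\rangle|+|\langle f,\Xi^xf'\rangle|\le C\|f\|_x\|f'\|_x .
\end{equation}
Now $\|f\|_x^2\le\kappa\|f\|^2$ and $\sum_x\|f\|_x^2\le\|f\|^2$. Also
$|\xi^x_{ab}|^2\le Cw_{ax}w_{xb}(w_{ab}+w_{ax}w_{xb})$. Thus, whatever the
phases,
\begin{equation}\label{eq:n1}
 \sum_x\big(\|\xi^xf\|^2+\|\Xi^xf\|^2\big)\le C\kappa\|f\|^2,\qquad
 \sum_x\|\xi^xe_a\|^2\le C\kappa^2 .
\end{equation}

Let $\cG=(\cL_{Q_tQ_t})^{-1}$ and $h=\cG w_{Q_t\cdot}$. Both have nonnegative
entries and norm at most $3/s$. The columns of $h$ have norm $\lesssim\kappa$.
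So do its rows, because $\mu_bh_{b\cdot}=w_b+w_{bQ_t}h$. For a column $f$ of $h$,
\[
 |(\xi^xf)_a|^2\le C\kappa\,\Big|\sum_{b\ne a,x}\overline{S_{ab}}f_bS_{bx}\Big|^2
 +C\kappa\,w_{ax}\|f\|_x^2 .
\]
Summed over $x$, the first term is at most $C\kappa\|f\|_a^2$. Summing also over
the columns, we obtain
\begin{equation}\label{eq:n2}
 \sum_x\|e_a^T\xi^xh\|^2\lesssim\kappa^3 .
\end{equation}

\smallskip\noindent
\emph{Step 3: the entries.}
Let $K_t=w_{\cdot Q_t}\cG w_{Q_t\cdot}$, so that $K_0=K$. Suppose $x$ is closed
next, and put $\tilde w=w+\mu_x^{-1}w_{\cdot x}w_{x\cdot}$, diagonal included.
Let $\cG_1$ be the restriction of $\cG$ to $Q_t\setminus\{x\}$. It is the Green
function after the star--mesh transformation. Block inversion shows that, on the
remaining ports,
\[
 K_t=\mu_x^{-1}w_{\cdot x}w_{x\cdot}+\tilde w\,\cG_1\tilde w,\qquad
 \cG_1\tilde w=h .
\]
The new Green function is $\cG_2=(\cG_1^{-1}+\Xi^x)^{-1}$, with $\Xi^x$
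restricted to $Q_t\setminus\{x\}$. It has nonnegative entries, and
$\|\cG_2\|\lesssim1$ by \eqref{eq:bil}. Entrywise,
$0\le w'\le\tilde w+\xi^x$. With $\Psi^x=\xi^x-\Xi^xh$ we have
$\tilde w+\xi^x=\cG_2^{-1}h+\Psi^x$ on the rows in $Q_t\setminus\{x\}$.
Expanding the square gives the entrywise bound
\begin{equation}\label{eq:K}
 K_{t+1}+w_{\cdot x}w_{x\cdot}\le K_t
 +\big(\xi^xh+h^T\xi^x-h^T\Xi^xh\big)+\Psi^{xT}\cG_2\Psi^x .
\end{equation}

Fix $a\in\Omega$ and consider row $a$, restricted to $\Omega$. The bracket is
centered. By \eqref{eq:n1} and \eqref{eq:n2}, the squared norms of its rows sum
over $x$ to $\lesssim\kappa^3$. Moreover
\[
 \sum_x\|\Psi^xe_a\|^2\lesssim\kappa^2,\qquad
 \sum_x\|\Psi^xf\|^2\lesssim\kappa\|f\|^2 .
\]
By Cauchy--Schwarz, the rows of the last term in \eqref{eq:K} have a sum of norm
$\lesssim\kappa^{3/2}$, and their squared norms sum to $\lesssim\kappa^3$. So
Lemma~\ref{lem:mart} applies with $v\lesssim\kappa^{3/2}$. Let $I_{ab}$ be the
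sum of $w_{ax}w_{xb}$ over the steps made so far, each term taken just before
$x$ was closed. Since $K_t\geq0$, summation of \eqref{eq:K} yields, for open
$a,b\in\Omega$,
\[
 I_{ab}+e^{-n}\le K_{ab}+\rho_{ab},\qquad
 \sum_b\rho_{ab}^2\lesssim\ell^2\kappa^3 .
\]
The last quantity is at most $su$.

By \eqref{eq:one}, $S_{ab}$ is a martingale. Once $x$ is known, its next
increment is centered and bounded by $3(w_{ax}w_{xb})^{1/2}$. Apply the
Azuma--Hoeffding inequality on each of the $O(n)$ dyadic ranges of
$I_{ab}+e^{-n}$. Outside probability $e^{-c\ell}$, the squared displacement of
$S_{ab}$ is at most $\ell(I_{ab}+e^{-n})$, for all times and all $a,b\in\Omega$.
This proves assertion 2. The rows of $K$ have norm at most $s^{-1}\sqrt u$.
Hence $\|w_a\|_2\le C\ell s^{-1}\sqrt u$ and $|S_{aa}|\le\frac12+s$, which
improves \eqref{eq:s2}.

\smallskip\noindent
\emph{Step 4: the energy.}
Let $\Var_x(f)=\min_{t'}\sum_{a\in\Omega}w_{xa}(f_a-t')^2$. We claim that
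\begin{equation}\label{eq:var}
 \sum_x\Var_x(f)\le2\cD_t(f),\qquad \Var_x(f)\lesssim\kappa^\gamma\cD_t(f).
\end{equation}
The first bound follows by taking $t'=f_x$. For the second, take $t'$ from
Lemma~\ref{lem:kato}, applied to $f|_{\Omega\setminus Q}$. That lemma handles
the ports $a\notin Q$. For $a\in Q_t$,
\begin{equation}\label{eq:tie}
 (f_a-t')^2\le\frac8s\sum_{b\in\Omega\setminus Q}w_{ab}
 \big[(f_a-f_b)^2+(f_b-t')^2\big].
\end{equation}
Multiply by $w_{xa}\le\kappa$, sum over $a$, and use the lemma again with
$\pi_b=\sum_aw_{xa}w_{ab}\le\kappa$. This proves \eqref{eq:var}. By
\eqref{eq:tie}, the squared oscillation of $f$ is also $\lesssim\cD_t(f)$.

Let $\widetilde\cD(f)=\min_{f_x}\cD_t(f)$. The penalty does not involve $f_x$.
So by \eqref{eq:xi}, $\cD_{t+1}=\widetilde\cD+\Xi^x_\Omega$ up to an error of
relative size $e^{-n/2}$. Here $\Xi^x_\Omega$ is the energy of the conductances
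$\xi^x$ inside $\Omega$, and the error is due to $w(x,\Omega^c)\le e^{-2n}$. The
proof of \eqref{eq:bil} applies to $\Xi^x_\Omega$, with an additional error
$Ce^{-n}$ in the row sums. This form is unchanged when constants are added to
its arguments, and $\Var_x$ does not involve $f_x$. Hence, by \eqref{eq:var},
\begin{equation}\label{eq:form}
 |\Xi^x_\Omega(f,f')|^2\lesssim
 \big(\kappa^\gamma\Var_x(f)+e^{-n}\widetilde\cD(f)\big)\widetilde\cD(f').
\end{equation}
In particular $\cD_{t+1}\ge\widetilde\cD/2$.

Let $f_\chi$ be a maximizer for $\cR_t(\chi)$. It is also one for
$\widetilde\cD$, with the same value. Completing the square gives, up to a
relative error $Ce^{-n/2}$,
\[
 \cR_{t+1}(\chi)\le\cR_t(\chi)-\Xi^x_\Omega(f_\chi,f_\chi)
 +2\sup_{f'}\frac{\Xi^x_\Omega(f_\chi,f')^2}{\widetilde\cD(f')} .
\]
Regard the last two terms as symmetric matrices in the inner product $\cR_0$.
The first is centered. By \eqref{eq:s3}, \eqref{eq:var} and \eqref{eq:form}, its
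squares sum over $x$ to $\lesssim\kappa^\gamma$. The second is nonnegative and
sums to $\lesssim\kappa^\gamma$. Lemma~\ref{lem:mart} gives
$\cR_t\le(1+s)\cR_0$, which improves \eqref{eq:s3}. Inverting this inequality at
the final time, we get
\[
 (1+s)\big(D'_\Omega(f)+\cN_B(f)\big)\ge\min_{\hat f}D_\Omega(\hat f)+\cN_B(f),
\]
and assertion 3 follows. We have used at most $n^C$ events of probability
$e^{-c\ell}$.
\end{proof}

\subsection{Thinning the open ports}

The kernel $K$ of Theorem~\ref{thm:tile} has a majorant which does not depend on
$Q$. Put
\[
 \overline K=w+\sum_{0\le j\le s^{-2}}wP^jw .
\]
Since $\|P_{QQ}\|\le1-s$, we have $w+K\le\overline K$ entrywise, up to a matrix
of norm $e^{-1/(2s)}$. By Lemma~\ref{lem:spread} and \eqref{eq:u},
\begin{equation}\label{eq:Kbar}
 \|\overline K_a\|_2^2\le C\|w_a\|_2^2+Cs^{-4}n^{-\gamma/3}
 \le C(\|w_a\|_2^2+su).
\end{equation}
A port is \emph{central} in a tile if it lies within $10L$ of its center. Every
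port is central in some tile.

\begin{lemma}\label{lem:select}
Let the open ports be $r$-sparse, $r\ge1/N$. In each tile there is a set $Q$ of
open ports, with $o\notin Q$, such that for $A'=A\setminus Q$:
\begin{enumerate}
\item $w(a,A')\ge s$ for $a\in Q$;
\item the ports of $A'$ in the tile are $\ell r$-sparse;
\item $\sum_{b\in A',\,b\ne a}\overline K_{ab}^2\le2\ell\sqrt s\,u$ for central
$a\in A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that two open ports of the tile \emph{conflict} if they violate
$\ell r$-sparseness, or if $\overline K_{ab}^2>\sqrt s\,u$. By {\bf A1} and
\eqref{eq:Kbar}, each has at most $Cs^{-1/2}$ conflicts. Mark the open ports of
the tile independently with probability $4s$, and mark $o$ surely. Keep $o$, and
keep each marked port which conflicts with no marked port. Let $Q$ consist of
the rest. Then assertion 2 holds.

The mean of $w(a,A')$ is at least $2s$. The squared influences of the marks on
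it sum to at most $C\sqrt u/s$. By the bounded differences inequality,
assertion 1 fails at $a$ with probability at most $\exp(-cs^3/\sqrt u)$.

The part of the sum in assertion 3 which comes from the tile is bounded by a sum
of independent terms of size at most $\sqrt s\,u$, with mean at most
$C\sqrt s\,u$. It exceeds $\ell\sqrt s\,u$ with probability at most
$e^{-c\ell}$. A path which contributes to $\overline K_{ab}$ with $b$ outside
the tile contains a step longer than $s^2L$. Such paths have total weight at
most $e^{-n}$. A union bound shows that some outcome has all three properties.
\end{proof}

A \emph{round} consists of the following. In every tile of one color, choose $Q$
by Lemma~\ref{lem:select}, and close it with any phases for which the
conclusions of Theorem~\ref{thm:tile} hold. All these choices refer to the
configuration before the round.

\begin{proposition}\label{prop:thin}
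Let $Z$ be admissible, with $\|\Gamma\|_{n^p}\le e^n$,
$\|w_a\|_2^2\le n^{-\delta}$, $|S_{aa}|\le1/4$ and $D\ge\frac32\beta\cN$.
Perform $m$ rounds, taking the colors cyclically. Then each round is mild and
leads to an admissible configuration. At the end the open ports are
$(n^2/N^2)$-sparse and $\|w_a\|_2^2\le n^{-\gamma/4}$.
\end{proposition}

\begin{proof}
Consider one round, and assume \eqref{eq:u}. By Lemma~\ref{lem:local}.2 the new
configuration is regular, with $\|M\|\le3s^{-2}$. Up to a negligible matrix, the
new $S$ equals the result of Theorem~\ref{thm:tile} inside each
$\Omega\times\Omega$, and the old $S$ elsewhere. By Lemma~\ref{lem:local}.1 the
decay length grows by a factor $n^2$. So it never exceeds $n^{p+2m}=L/n^4$.

Extend $f$ into each $Q$ by the minimizer in Theorem~\ref{thm:tile}.3. The
extension is in $\ell^2$ by the maximum principle. The dilated tiles have
bounded overlap, so the forms $\cN_B$ sum to at most $C\cN$. The edges from $Q$
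to $\Omega^c$ are covered by \eqref{eq:negl}. Together with
Theorem~\ref{thm:tile}.2 for $a=b$, this shows that the round is mild.

Theorem~\ref{thm:tile}.2, \eqref{eq:Kbar} and Lemma~\ref{lem:select}.3 give
\[
 \|w'_a\|_2^2\le C\ell^2(\|w_a\|_2^2+su)\ \text{ for all }a,\qquad
 \|w'_a\|_2^2\le C\ell^3\sqrt s\,u\ \text{ for central }a .
\]
During a cycle of $m_0$ rounds which starts with the bound $u\le n^{-\delta}$,
we may therefore use the bound $\ell^{3i}u\le n^{-\delta/2}$ after $i$ rounds.
Every port is central at least once. So the cycle ends with the bound
$\ell^{3m_0+1}\sqrt s\,u\le u/\ell$. It also multiplies the sparseness by
$\ell$, since the distances involved are below $L$. We start the next cycle with
$\max(u/\ell,n^{-\gamma/4})$. After $\lceil1/\nu\rceil$ cycles the claim follows.
\end{proof}

\section{Restoring the true potential}\label{sec:repair}

In this section $Z$ is admissible, and
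\[
 \|w_a\|_2\le\kappa:=n^{-\gamma/8},\qquad \tau:=\kappa^{\gamma/4}=n^{-2\delta}.
\]
Let $\cC$ be a set of at most $\ell$ ports, in whose rows $Z$ has no
off-diagonal entries. Let $\Theta_\cC$ be a symmetric unitary matrix on
$\ell^2(\cC)$ which couples only ports at the same vertex. A \emph{repair} is a
change $Y$ which installs $\Theta_\cC$ on $\cC$, and closes some further ports
within distance $L$ of $\cC$. Let $Q$ be the set of all newly closed ports. The
repair is \emph{successful} if
\[
 \|M(Y)\|\le e^{Cn},\qquad |Q|\le2\ell^2/\tau ,
\]
and the change $\Delta$ of $S$ on the remaining ports has rows satisfying
\begin{equation}\label{eq:succ}
 \|\Delta_a\|_2^2\le18\,w(a,Q)+\pi_a,\qquad\text{where}\quad
 \sup_a\pi_a\le\ell^7\tau,\quad\sum_a\pi_a\le8\ell .
\end{equation}

We need one classical fact. If $K$ is a contraction matrix, then $(1-zK)^{-1}$
has positive real part for $|z|<1$. Kolmogorov's weak-type theorem for conjugate
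functions \cite{Katz}, with polarization, gives for unit vectors $v,v'$ and
uniform $\alpha$
\begin{equation}\label{eq:kol}
 \P\big(|\langle v,(1-e^{i\alpha}K)^{-1}v'\rangle|>t\big)\le C/t .
\end{equation}

\begin{lemma}\label{lem:repair}
There are a set $\mathcal B$ of exceptional matrices, and a rule which chooses
the ports to be closed from $Z$, $\Theta_\cC$ and the phases used so far, such
that:
\begin{enumerate}
\item For each $\Theta_\cC$ and uniform $\alpha$,
$\P(e^{i\alpha}\Theta_\cC\in\mathcal B)\le C\ell^3e^{-n}$.
\item If $\Theta_\cC\notin\mathcal B$, and the chosen ports receive independent
uniform phases, the repair is successful with probability at least
$1-e^{-c\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow two configurations. The first, $Z^\flat$, arises from $Z$ by closing
the open ports of $\cC$ with the phase $1$. The second, $Z^\sharp$, has
$\Theta_\cC$ on $\cC$. All later closings are made in both.

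As long as $|Q|\le2\ell^2/\tau$, we have
$\|S_{QQ}\|\le\frac12+|Q|\sqrt\kappa\le\frac23$. So, for any phases, $Z^\flat$
is regular and
\begin{equation}\label{eq:flat}
 S^\flat=S+S_{\cdot Q}MS_{Q\cdot},\qquad\|M\|\le3 .
\end{equation}
The entries of $S^\flat$ are thus at most $2\sqrt\kappa$ off the diagonal, and
at most $3/5$ on it. By Lemma~\ref{lem:local}.1,
$\|\Gamma^\flat\|_{L/n^2}\le e^{Cn}$.

Let $Z^0$ be $Z^\flat$ with $\cC$ reopened. It is regular. Indeed,
$1-Z^0\Sigma$ is Fredholm of index zero. If $\psi=Z^0\Sigma\psi$, comparison of
norms shows that $\Sigma\psi$ vanishes on the open ports, so that
$\psi=Z^\flat\Sigma\psi$ and $\psi=0$. Let $K=\Gamma(Z^0)_{\cC\cC}$, a
contraction. Define $\mathcal B$ as the set of $\Theta_\cC$ for which
$\|(1-\Theta_\cC K)^{-1}\|\le e^n$ fails. Assertion 1 follows from
\eqref{eq:kol}.

Outside $\mathcal B$, $Z^\sharp$ is regular and
$\Gamma^\sharp_{\cC\cC}=K(1-\Theta_\cC K)^{-1}$ has norm at most $e^n$. At this
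and all later times, \eqref{eq:res} gives
\begin{equation}\label{eq:diff}
 \Gamma^\sharp-\Gamma^\flat=\Gamma^\flat M_0\Gamma^\flat,\qquad
 M_0=1_\cC M_01_\cC,\qquad\|M_0\|\le2+4\|\Gamma^\sharp_{\cC\cC}\| .
\end{equation}
In particular $\|\Gamma^\sharp\|\le e^{Cn}$ at the start.

We now make at most $\ell$ attempts. By \eqref{eq:diff} the symmetric matrix
$S^\sharp-S^\flat$ has rank at most $\ell$. Write it as $J\Upsilon J^T$, where
$J$ is an isometry onto its range and $\|\Upsilon\|\le2$. Let $Q_1$ be the set
of open ports within distance $L$ of $\cC$ at which the row of $J$ has squared
norm greater than $\tau$. Then $|Q_1|\le\ell/\tau$. Close $Q_1$, and let
$M^\flat,M^\sharp$ be the corresponding matrices \eqref{eq:res} in the two
systems. By the resolvent identity, the new difference is
\[
 J_1\big(\Upsilon+\Upsilon J^TM^\sharp J\Upsilon\big)J_1^T,\qquad
 J_1=1_{Q_1^c}(1+S^\flat M^\flat)J .
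\]
Here $\|M^\flat\|\le3$, so $\|J_1\|\le4$. Within distance $L$ of $\cC$, the rows
of $J_1$ have norm at most $\sqrt\tau+6\sqrt{|Q_1|\kappa}\le2\sqrt\tau$.

The law of the new phases is invariant under a common rotation. So
\eqref{eq:kol} shows that $\|J^TM^\sharp J\|\le C\ell^3$ with conditional
probability at least $1/2$. When this happens, we stop. Also
$\|M^\sharp\|\le e^{\sqrt n}$ in all attempts, outside probability
$n^Ce^{-\sqrt n}$. By \eqref{eq:ward} and \eqref{eq:res}, each attempt then
multiplies $1+\|\Gamma^\sharp\|$ by at most $3e^{\sqrt n}$. Thus
$\|\Gamma^\sharp\|\le e^{Cn}$ at the end, and $\|M(Y)\|\le e^{Cn}$.

On stopping, the rows of $S^\sharp-S^\flat$ near $\cC$ have squared norm at most
$C\ell^6\tau$. Beyond distance $L$ they are smaller than $e^{-n}$, by
\eqref{eq:diff} and the decay of $\Gamma^\flat$. Their squared norms sum to at
most $4\ell$. With \eqref{eq:flat} this proves \eqref{eq:succ}.
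\end{proof}

\begin{proposition}\label{prop:repair}
Perform successful repairs simultaneously on sets $\cC$ of diameter at most
$10\ell L$ and mutual distance greater than $10L$. The passage is mild, and the
new configuration satisfies
\[
 \|\Gamma'\|_{n^{2p}}\le e^{n^2},\qquad\|w'_a\|_2^2\le n^{-2\delta}.
\]
\end{proposition}

\begin{proof}
Lemma~\ref{lem:local}.2 gives the first bound, since $nL=n^{2p}$. It also shows
that $S'=S+\sum1_\Omega\Delta1_\Omega$ up to a negligible matrix, where the sets
$\Omega$ are the $2L$-neighborhoods of the sets $\cC$. By \eqref{eq:succ},
$\|\Delta_a\|_2^2\le\ell^8\tau$. This controls the diagonal. The triangle
inequality in $\ell^4$ gives
$\|w'_a\|_2^2\le C(\kappa^2+\ell^{16}\tau^2)\le\tau$.

For each $\cC$ take a ball $B\supset\Omega$ of radius $13\ell L$ centered in
$\cC$. Let $t$ be given by Lemma~\ref{lem:kato} for $f$ and $B$, and put
$\hat f=t$ on $Q$. That lemma and \eqref{eq:succ} give
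\[
 \sum_{x\in Q}\sum_{a\in\Omega}w_{xa}(\hat f_a-t)^2
 +\|[1_\Omega\Delta1_\Omega,f-t]\|_{HS}^2
 \le C\big(|Q|\kappa^\gamma+\ell^8\tau^\gamma\big)\cN_B(f).
\]
The balls $C_2B$ overlap at most $C\ell^{d_0}$ times. As $\nu$ is small, the
right sides sum to at most $n^{-c}\cN(f)$. The edges from $Q$ to $\Omega^c$ are
covered by \eqref{eq:negl}. The triangle inequality for the Hilbert--Schmidt
norm now shows that the passage is mild.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

Fix a port $o$ and an energy $E\in I$ at which $F_o(E+i0)$ exists almost surely.
Put $n_k=N^{2^k}$, $\ell_k=n_k^\nu$ and $R_k=n_k^p$. Stage $k$ works at the scale
$n=n_k$, so that $nL=R_{k+1}$. We construct a sequence of configurations,
together with a set of pending ports. At every closed port which is not pending,
the configuration will agree with the true one. All auxiliary randomness is
independent of $H$. Objects whose existence was proved probabilistically are
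chosen by repeated auxiliary sampling.

\subsection{The initial frame}

Enumerate the vertices. At $x$, having fixed the frame at the earlier vertices,
\emph{accept} the true $W_x$ if:
\begin{itemize}
\item[i)] the entries of $W_x^TW_x$ have squared modulus at most $N^{-1/2}$;
\item[ii)] for each earlier $y$ with $|\sigma_{xy}|^2>N^{-1/2}$, the doubly
stochastic matrix $(|(W_x^TW_y)_{ij}|^2)$ has entries at most $N^{-1/2}$, and
norm at most $1/2$ on vectors of sum zero.
\end{itemize}
Otherwise \emph{reject} it, use an auxiliary matrix with these properties, and
declare all ports at $x$ pending. There are at most $N^{1/2}$ vertices $y$ to be
checked. By Lemma~\ref{lem:haar}, the conditional probability of a rejection is
at most $e^{-\ell_0}$. We count these decisions as trials of stage $0$.

\begin{lemma}\label{lem:init}
In this frame the configuration $Z=0$ satisfies $\|\Gamma\|_{R_0}\le2$,
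$|S_{aa}|\le N^{-1/4}$, $\|w_a\|_2^2\le N^{-1/2}$ and $D\ge2\beta\cN$, with
$\beta>0$ independent of $N$ and $E\in I$.
\end{lemma}

\begin{proof}
The first bound is the Combes--Thomas estimate for $\sigma$. All entries of $P$
are at most $N^{-1/2}$, which gives the next two. Let $g(x)$ be the mean of $f$
over the ports at $x$, and $\tilde f=f-g$. Then ii) gives
\[
 D(f)\ge\frac N2\|[\sigma,g]\|_{HS}^2+\frac12\sum_x\|\tilde f_x\|^2
 \sum_{y\ne x,\ |\sigma_{xy}|^2>N^{-1/2}}|\sigma_{xy}|^2 .
\]
By \eqref{eq:comm} with $g=1_{\{x\}}$, we have
$\sum_{y\ne x}|\sigma_{xy}|^2\ge c$. The omitted terms have a sum tending to
zero with $1/N$, uniformly, by exponential decay. Another use of \eqref{eq:comm}
concludes the proof.
\end{proof}

\subsection{The stages}

Stage $k$ consists of the $m$ rounds of Proposition~\ref{prop:thin}, followed by
one round of repairs. Each trial is also given an independent coin, which forces
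its rejection with probability $e^{-\ell_k}$.

\smallskip\noindent
\emph{Tile trials.} For each tile of the current color, choose $Q$ by
Lemma~\ref{lem:select}. Test the true phases on the non-pending ports of $Q$,
and fresh auxiliary phases on the pending ones. Accept if the conclusions of
Theorem~\ref{thm:tile} hold and the coin permits. Otherwise use auxiliary phases
for which they hold, and declare $Q$ pending.

\smallskip\noindent
\emph{Repair trials.} Join two pending ports if their distance is at most $10L$.
On each component $\cC$ with $|\cC|\le\ell$ run the rule of
Lemma~\ref{lem:repair}, with the true configuration on $\cC$ and the true phases
nearby. Accept if the repair is successful and the coin permits. In that case
perform it, and $\cC$ ceases to be pending. Otherwise change nothing, and
declare all open ports within distance $L$ of $\cC$ pending.

\smallskip
All rounds are mild, and $\sum_k(m+1)n_k^{-c}$ is small. So, by
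Lemma~\ref{lem:init} and Propositions~\ref{prop:thin} and~\ref{prop:repair}, the
hypotheses of Proposition~\ref{prop:thin} hold at the start of every stage, for
every outcome. In particular, the configuration $Z_k$ at the start of stage $k$
has $(n_k/N^2)$-sparse open ports, and
\begin{equation}\label{eq:inv}
 \|\Gamma(Z_k)\|_{R_k}\le e^{n_k},\qquad|S_{aa}|\le\tfrac14 .
\end{equation}

The \emph{record} consists of the frame, the chosen sets $Q$ of the tile trials,
the configurations, and the decisions so far. It does not contain the values
tested in rejected trials.

\begin{lemma}\label{lem:cond}
Given the record before a round, the true phases at open non-pending ports are
independent and uniform, and independent of the true data at pending ports. The
trials of a round of stage $k$ are conditionally independent, and each is
rejected with probability at most $e^{-c\ell_k}$.
\end{lemma}

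\begin{proof}
After the choice of the frame, the true data have a product law. Its factors are
uniform phases, and a block at each rejected vertex. Each factor is invariant
under multiplication by $e^{i\alpha}$.

An accepted trial reveals the true values it used, and gives no information on
the others. A rejected trial of stage $j$ multiplies the conditional density,
before normalization, by the probability of rejection given the true data.
Because of the coin, this factor lies in $[e^{-\ell_j},1]$. It depends only on
ports which are pending afterwards. At every later round of repairs those ports
lie in one component, or else were tested in a tile trial of the current stage.
A port takes part in at most one rejected tile trial, and in at most one
rejected repair trial per stage.

To remove the exception just mentioned, we include in the definition of a repair
trial the requirement that $\cC$ contain no port which became pending in a tile
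trial of the current stage. Then every factor which involves $\cC$ has support
of diameter at most $2R_k<10L$, and so involves only $\cC$. This proves the
independence statements, by induction over the rounds. It also shows that the
conditional density of $\Theta_\cC$, relative to a rotation invariant law, is at
most $\exp(\ell_k^2(k+1))\le e^{n_k/2}$. By Lemma~\ref{lem:repair}.1 the
probability that $\Theta_\cC\in\mathcal B$ is at most $e^{-n_k/3}$. The bound on
rejections now follows from Theorem~\ref{thm:tile} and Lemma~\ref{lem:repair}.2.
\end{proof}

From now on, repair trials are understood to include the requirement introduced
in this proof.

\subsection{Pending ports are rare}

\begin{lemma}\label{lem:rare}
The probability that a given vertex carries a pending port at the end of stage
$k$ is at most $\exp(-n_k^{c})$.
\end{lemma}

\begin{proof}
Label a trial by its round and by a vertex: the tested vertex, the center of the
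tile, or the first vertex of $\cC$. A rejected trial of stage $j$ affects only
ports within $R_{j+1}$ of its label. Give such a label the weight
$e^{-c\ell_j}$. By successive conditioning, the probability that all labels of a
given finite set belong to rejected trials is at most the product of their
weights.

Choose an integer $h\ge1$ with $2^{-h}(2pd_0+2)\le\nu/2$. For $k\ge h$, a ball
of radius $6R_{k-h+1}$ then contains at most $\sqrt{\ell_k}$ ports. Suppose that
$x$ carries a pending port at the end of stage $k$. One of two cases occurs.
\begin{itemize}
\item[i)] A trial of a stage $j>k-h$, with label within $2R_{k+1}$ of $x$, was
rejected.
\item[ii)] There was no such rejection. Then $k\ge h$, and all ports within
$R_{k+1}$ of $x$ which are pending during stage $k$ were pending at the end of
stage $k-h$. No repair was tried at $x$ in stage $k$, so the component there has
more than $\ell_k$ ports. Hence there are $\lceil\sqrt{\ell_k}\,\rceil$ vertices
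within $R_{k+1}$ of $x$, at mutual distances greater than $6R_{k-h+1}$, which
carried pending ports at the end of stage $k-h$.
\end{itemize}
Define a \emph{witness} for $(x,k)$ recursively, as a single label as in i), or
a union of witnesses for vertices as in ii). By induction its labels lie within
$3R_{k+1}$ of $x$, so the union is disjoint. Let $v_k$ be the supremum over $x$
of the total weight of all possible witnesses. It bounds the probability in
question, and
\[
 v_k\le n_k^C\exp\big(-c\,n_k^{\nu2^{-h}}\big)
 +\big(n_k^Cv_{k-h}\big)^{\lceil\sqrt{\ell_k}\rceil},
\]
the last term being absent for $k<h$. For large $N$, induction gives
$v_k\le\exp(-n_k^{\nu2^{-h-2}})$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal A$ be the event that, for every $k$, no trial of stage $k$ with
label within $2R_{k+1}$ of $o$ is rejected, and no port within $R_{k+2}$ of $o$
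is pending at the end of stage $k$. By Lemmas~\ref{lem:cond}
and~\ref{lem:rare}, $\P(\mathcal A)\ge1/2$ for $N\ge N_0$, uniformly in
$E\in I$. On $\mathcal A$ the frame at $x_o$ is the true one, and $o$ stays open
and non-pending. By sparseness, every other port is eventually closed.

Let $\cF_k$ be generated by the record and the true data at the pending ports,
at the start of stage $k$. These $\sigma$-algebras increase. Let $Z_k^*$ arise
from $Z_k$ by installing the true data on all pending ports, and put
$z_k=E+ie^{-n_k^2}$. By Lemma~\ref{lem:cond} and the mean value property,
\[
 \E\big[F_o(z_k)\,\big|\,\cF_k\big]=\Gamma_{z_k}(Z_k^*)_{oo}
 \qquad\text{on }\mathcal A .
\]
We have $\|\Sigma_{z_k}-\Sigma_E\|_{R_k}\le Ce^{-n_k^2}$ and
$(1-Z\Sigma)^{-1}=1+Z\Gamma$. So \eqref{eq:inv} and a Neumann series give
$\|\Gamma_{z_k}(Z_k)-\Gamma_E(Z_k)\|_{R_k}\to0$. Moreover
\[
 \Gamma_{z_k}(Z_k^*)-\Gamma_{z_k}(Z_k)
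 =\Gamma_{z_k}(Z_k)\,(Z_k^*-Z_k)\,\Gamma_{z_k}(Z_k^*).
\]
The last factor has norm at most $Ce^{n_k^2}$. On $\mathcal A$, the middle
factor is supported at distance at least $R_{k+1}\ge n_k^5R_k$ from $o$. The
$(o,o)$ entry therefore tends to zero. By \eqref{eq:inv},
\[
 \limsup_k\big|\E[F_o(z_k)\,|\,\cF_k]\big|\le\tfrac14\qquad\text{on }\mathcal A .
\]
Finally, $F_o(z_k)\to F_o(E+i0)$ in $L^1$, and $1_{\mathcal A}F_o(E+i0)$ is
measurable with respect to $\bigvee_k\cF_k$. Martingale convergence gives
$|F_o(E+i0)|\le1/4$ on $\mathcal A$. Theorem~\ref{thm:crit} completes the proof.
\end{proof}

\section{Discussion}

We close with some comments on the scope of the result.

\medskip\noindent
1. {\em The background operator.} We used only that $T+U$ is real, symmetric,
bounded and of finite range, and that \eqref{eq:comm} holds. The theorem
therefore remains true for arbitrary real hopping amplitudes on the edges, with
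moduli bounded above and below.

\medskip\noindent
2. {\em Other random potentials.} The Cauchy law is used through the mean value
property, and large $N$ through Lemma~\ref{lem:init}. We do not prove the
analogue for $N=1$ and small $\lambda$. That would need information on transport
under $T+U$ at the given energy, which {\bf A1} and {\bf A2} do not supply.

\medskip\noindent
3. {\em Faster growth.} It is natural to conjecture that
Corollary~\ref{cor:main} extends to all transitive graphs, with transience as
the criterion. Our proof takes union bounds over tiles and colors the tiles with
boundedly many colors. It does not apply to graphs of superpolynomial growth.

\appendix
\section{Proof of the reflection criterion}\label{app:crit}

Let $G(z)=(H-z)^{-1}$, and write $\sigma$ for $\sigma(z)\otimes1$. From
$(1-\Theta)(H-z)=(1-\Theta\sigma)(T+U-z-i\lambda)$ one obtains
\[
 \Im G=\frac1{4\lambda}\,(1-\Theta)\,
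 \Re\big[1+2\sigma(1-\Theta\sigma)^{-1}\Theta\big]\,(1-\Theta)^* .
\]
The square bracket is conjugate, by $W^T$, to $1+2\Gamma_z(\Phi)\Phi$. If
$\theta$ is the phase of $o$, the real part of the $(o,o)$ entry of this matrix
is
\[
 \frac{1-|F_o|^2}{|1-\theta F_o|^2}.
\]
Here $\theta$ is independent of $F_o$, and $1-\Theta_x$ is almost surely
invertible. Fix $E$ at which all boundary values exist and are finite almost
surely. Let $\Pi=\Im G(E+i0)$, a positive semidefinite kernel. We conclude that,
almost surely, its block at $x$ vanishes if and only if $|F_o(E+i0)|=1$ for all
ports at $x$. This proves assertion 2 of Theorem~\ref{thm:crit}.

For assertion 1 we argue as in \cite{JL}. Let $H'=H+K$, where $K$ changes
finitely many blocks. Since $\Im G(z)=(\Im z)\,GG^*$,
\begin{equation}\label{eq:pi}
 \Pi'=(1-G'K)\,\Pi\,(1-G'K)^* .
\end{equation}
So the event $\{\Pi=0\}$ is almost surely unaffected by resampling finitely many
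blocks. By the zero--one law and the hypothesis, $\Pi\ne0$ almost surely, for
almost every $E\in I$.

Let $a\ne b$ be standard basis vectors with $H_{ab}\ne0$. Then $G_{ab}(z)$ is a
function of bounded type which behaves like $-H_{ab}/z^2$ as $z\to i\infty$. So
its boundary values are nonzero for almost every $E$. Suppose that
$\Pi_{aa}=0<\Pi_{bb}$ and $G_{ab}\ne0$. For $K=te_be_b^T$ with $t\ne0$, formula
\eqref{eq:pi} gives
\[
 \Pi'_{aa}=\frac{t^2|G_{ab}|^2\,\Pi_{bb}}{|1+tG_{bb}|^2}>0 .
\]
The supposed event thus occurs for at most one value of the entry $H_{bb}$,
given all the others, and has probability zero. The graph of nonzero entries of
$H$ is almost surely connected. Hence $\Pi_{aa}>0$ for all $a$. By Fubini's
theorem this holds almost surely for almost every $E\in I$, and
$I\subset\sigma_{\rm ac}(H)$.

Finally, write $G_{aa}(z)=(H_{aa}-f(z))^{-1}$, where the Herglotz function $f$
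does not depend on $H_{aa}$. The singular part in $I$ of the spectral measure of
$e_a$ is carried by the set of $E\in I$ at which $f(E+i0)$ fails to exist in the
open upper half-plane. This set is Lebesgue null and does not depend on
$H_{aa}$. By spectral averaging \cite{SW}, the integral of the spectral measure
over $H_{aa}$ is Lebesgue measure. So the set has spectral measure zero for
almost every $H_{aa}$. The conditional law of $H_{aa}$ is absolutely continuous,
and the singular spectrum in $I$ is therefore almost surely empty. \qed

\section{Verification of the geometric assumptions}\label{app:geo}

\begin{lemma}\label{lem:geo}
Suppose that $|B(x,r)|\asymp r^{d_f}$ for $r\ge1$, and that on every ball $B$ of
radius $r$,
\begin{equation}\label{eq:PI}
 \min_t\|g-t\|^2_{\ell^2(B)}\le Cr^{d_w}\cE(g;CB).
\end{equation}
If $d_f>d_w$, then {\bf A1} and {\bf A2} hold.
\end{lemma}

\begin{proof}
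Only {\bf A2} needs proof. Let $B$ have radius $r\ge1$, and let $g_t(y)$ be the
mean of $g$ over $B(y,t)$, so that $g_{1/2}=g$. By \eqref{eq:PI},
\[
 |g_t(y)-g_{2t}(y)|^2\le Ct^{d_w-d_f}\cE(g;B(y,Ct)).
\]
For $t\le r$ this bounds the squared supremum norm of $g_t-g_{2t}$ on $B$ by
$Ct^{d_w-d_f}\cE(g;CB)$, and its squared $\ell^2$ norm by $Ct^{d_w}\cE(g;CB)$.
Therefore
\[
 \|g_t-g_{2t}\|^2_{\ell^q(B)}\le Ct^{d_w-d_f(1-2/q)}\cE(g;CB).
\]
For $r\le t\le2r$, the difference between $g_t$ and the mean over $3B$ obeys the
same bound. For large $q$ the exponent is negative, and we sum over dyadic $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A transitive graph of polynomial growth is quasi-isometric to a Cayley graph of
a nilpotent group, has volume growth $r^{d_f}$, and is recurrent if and only if
$d_f\le2$ \cite{Woess}. It satisfies \eqref{eq:PI} with $d_w=2$, since this
holds on such groups and is invariant under quasi-isometries \cite{CSC}.
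Sub-Gaussian heat kernel bounds imply \eqref{eq:PI} \cite{BB2}. They give return
probabilities of order $t^{-d_f/d_w}$, so the graph is recurrent if and only if
$d_f\le d_w$. Now apply Lemma~\ref{lem:geo}, Theorem~\ref{thm:main} and
Proposition~\ref{prop:rec}.
\end{proof}

\section{An estimate for Haar unitaries}

\begin{lemma}\label{lem:haar}
Let $W$ be Haar distributed and $N$ large. With probability at least
$1-e^{-N^{1/20}}$, all entries of $W$ and $W^TW$ have squared modulus at most
$N^{-9/10}$, and $K=(|W_{ij}|^2)$ has norm at most $1/2$ on vectors of sum zero.
\end{lemma}

\begin{proof}
On the unitary group and on the unit sphere, a $1$-Lipschitz function deviates
from its mean by $t$ with probability at most $Ce^{-cNt^2}$ \cite{Meckes}. The
entries of $W$ and $W^TW$ are centered and $2$-Lipschitz, which gives the first
claim.

Condition on row $j$, and suppose its entries obey this bound. For $i\ne j$, row
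$i$ is uniform on the unit sphere of the orthogonal complement. As a function of
it, $(KK^T)_{ij}$ has Lipschitz constant $2N^{-9/10}$ and mean
$1/N+O(N^{-19/10})$. It is thus within $N^{-13/10}$ of $1/N$, outside
probability $Ce^{-cN^{1/5}}$. The diagonal entries of $KK^T$ are at most
$N^{-9/10}$. So on vectors of sum zero, $KK^T$ has norm $O(N^{-3/10})$.
\end{proof}

\end{document}
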